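\documentclass[12pt,reqno]{amsart}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}

\renewcommand{\thesubsection}{\arabic{subsection}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\title[Interpolation in Denjoy domains]
{Sums of simple fractions and \\ Carleson's interpolation problem \\
in Denjoy domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe in metric terms the interpolating sequences for bounded
analytic functions off an arbitrary closed subset of the real line, and
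prove that in these domains weak interpolation implies interpolation.
Both results extend to subsets of convex curves and of $C^{1+\alpha}$ arcs.
\end{abstract}
\maketitle

\subsection{Interpolating sequences and sums of simple fractions.}

Let us recall Carleson's interpolation theorem. For an open set
$\Omega\subset\C$, let $H^\infty(\Omega)$ be the algebra of bounded analytic
functions in $\Omega$, with the supremum norm. A sequence $Z=\{z_n\}$ of
distinct points of $\Omega$ is \emph{interpolating} for $\Omega$, with
constant $M$, if every problem
$$
f(z_n)=w_n,\qquad |w_n|\le 1,
$$
has a solution $f\in H^\infty(\Omega)$ with $\|f\|\le M$. It is \emph{weakly
interpolating}, with constant $M$, if there are $f_n\in H^\infty(\Omega)$
such that $f_n(z_k)=\delta_{nk}$ and $\|f_n\|\le M$. We write $B(w,R)$ for
the open disc with center $w$ and radius $R$.

\begin{tha} {\rm(Carleson \cite{Ca1})}
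For a sequence $Z$ in the upper half-plane, the following are equivalent:
$Z$ is interpolating; $Z$ is weakly interpolating; $Z$ is separated in the
hyperbolic metric and, for some $A$ and all discs $B(w,R)$,
\begin{equation}
\label{carl}
\sum_{z_n\in B(w,R)}\min(\im z_n,R)\le AR.
\end{equation}
A weakly interpolating sequence with constant $M$ is interpolating with a
constant $K(M)\ge1$ which depends only on $M$.
\end{tha}

A proof can be found in \cite[Chapter~VII]{Ga3}. Inequality (\ref{carl})
means that $\sum(\im z_n)\delta_{z_n}$ is a Carleson measure. Stout
\cite{St} carried the theory over to finite Riemann surfaces, and Narita
\cite{Na} showed that in an arbitrary plane domain interpolation is a local
property.

Among infinitely connected domains, a basic class is formed by the
\emph{Denjoy domains} $\C\setminus E$, where $E$ is a proper closed subset of
$\R$. Denote by $|X|$ the length (one-dimensional Hausdorff measure) of $X$.
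If $E$ is \emph{homogeneous}, that is, $|E\cap B(x,r)|\ge cr$ for $x\in E$
and $r>0$, then the function theory of $\C\setminus E$ is close to that of
the half-plane; see Carleson \cite{Ca2}, and also \cite{JM, Zi, GN}. For
arbitrary $E$, Garnett and Jones proved the corona theorem, and one of the
main steps in their proof amounts to a sufficient condition for
interpolation.

\begin{thb} {\rm(Garnett--Jones \cite{GJ})}
Let $Z$ be an interpolating sequence for the upper half-plane, and let the
harmonic measure of $E$ in the half-plane be bounded away from zero on $Z$.
Then $Z$ is a finite union of interpolating sequences for $\C\setminus E$.
\end{thb}

This theorem leaves out the real points, and all the points from which $E$ is
seen under a small angle. Our aim is to describe all interpolating sequences,
with no assumption on $E$. As far as we know, neither a metric description,
nor the equivalence of interpolation and weak interpolation, has been
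available in this generality.

Only a few properties of the line will matter. A closed connected set
$\Gamma\subset\C$ with more than one point will be called \emph{regular} if,
for some $V\ge1$,
\begin{equation}
\label{reg}
|\Gamma\cap B(z,r)|\le Vr,\qquad z\in\C,\ r>0.
\end{equation}
We call it \emph{admissible} if, in addition, there is a Borel function
$\tau$ on $\Gamma$ with $|\tau|=1$ such that
\begin{equation}
\label{adm}
\int_\Gamma\Bigl|\im\frac{\tau(t)}{t-z}\Bigr|\,|dt|\le V,\qquad z\in\C.
\end{equation}
Here $|dt|$ is the length measure. The real line is admissible, with $\tau=1$
and $V=\pi$. If $\tau$ is the unit tangent to a curve, then the integral in
(\ref{adm}) is the variation of $\arg(t-z)$, a quantity familiar from the
theory of double layer potentials \cite{Kr}. It is bounded for convex curves
and for compact $C^{1+\alpha}$ arcs. Any finite union of admissible sets
becomes admissible when they are joined by segments.

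Throughout the paper, $E$ is a closed subset of a regular set $\Gamma$, and
$\Omega=\C\setminus E$; we do not require $\Omega$ to be connected. For
$z,w\in\Omega$ and $r,\eta>0$, put
\begin{gather*}
D(z,w)=\int_E\frac{|z-w|}{|t-z|\,|t-w|}\,|dt|,\qquad
\Lambda(z,r)=\int_{E\cap B(z,r)}\frac{|dt|}{|t-z|},\\
r_\eta(z)=\sup\{r:\Lambda(z,r)\le\eta\}.
\end{gather*}
Then $\dist(z,E)\le r_\eta(z)\le\infty$, and $\Lambda(z,r)\le\eta$ exactly
when $r\le r_\eta(z)$. We say that $Z$ is \emph{separated} if
$D(z_n,z_k)\ge\delta>0$ for $n\ne k$. We say that $Z$ satisfies the
\emph{packing condition} if, for some $\eta>0$ and $A<\infty$,
\begin{equation}
\label{pack}
\sum_{z_n\in B(w,R)}\min(r_\eta(z_n),R)\le AR,\qquad w\in\C,\ R>0.
\end{equation}
This inequality persists when $\eta$ decreases.

For $E=\R$ we have $r_\eta(z)=\cosh(\eta/2)\,|\im z|$, and (\ref{pack}) turns
into (\ref{carl}). In general, $r_\eta(z)$ can be much larger than
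$\dist(z,E)$. If the density of $E$ around $z$ is about $\e$ on all the
scales involved, then the logarithm of their ratio is of order $\eta/\e$.

\begin{thm}
\label{main}
Let $E$ be an arbitrary closed subset of the real line or, more generally, of
an admissible set. For a sequence $Z$ of distinct points of
$\Omega=\C\setminus E$, the following conditions are equivalent:
\begin{itemize}
\item[{\rm(1)}] $Z$ is interpolating for $\Omega$;
\item[{\rm(2)}] $Z$ is weakly interpolating for $\Omega$;
\item[{\rm(3)}] for some $M$, and for all finitely supported sequences
$\{a_n\}$ with $\sum a_n=0$,
$$
\sum_n|a_n|\le M\int_E\Bigl|\sum_n\frac{a_n}{t-z_n}\Bigr|\,|dt|;
$$
\item[{\rm(4)}] $Z$ is separated and satisfies the packing condition.
\end{itemize}
The constants in each condition can be bounded in terms of $V$ and the
constants in any other one.
\end{thm}

The implication $(1)\Rightarrow(2)$ is obvious. In this section we prove that
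$(1)\Rightarrow(3)\Rightarrow(4)$ and $(2)\Rightarrow(4)$, using only the
regularity of $\Gamma$. The implication $(4)\Rightarrow(1)$ is the subject of
Section~2.

Two consequences of (\ref{reg}) will be used repeatedly:
\begin{equation}
\label{tail}
\int_{E\setminus B(z,r)}\frac{|dt|}{|t-z|^2}\le\frac{2V}{r},\qquad
\Lambda(z,\kappa r)\le\Lambda(z,r)+\kappa V\quad(\kappa\ge1).
\end{equation}
Part (b) of the next lemma is well known for compact $E$, see
\cite[Chapter~19]{Mat}. Both parts are proved in Section~3.

\begin{lem}
\label{cauchy}
{\rm(a)} For $z\in\Omega$ and $\rho,\sigma>0$, the area mean of $D(z,\cdot)$
over $B(z,\rho)$ does not exceed $5\Lambda(z,\sigma)+8V\rho/\sigma$.

{\rm(b)} For every $f\in H^\infty(\Omega)$ there is a Borel function $b$ on
$E$ such that $|b|\le\|f\|$ and
$$
f(z)-f(w)=\int_E\Bigl(\frac1{t-z}-\frac1{t-w}\Bigr)b(t)\,|dt|,
\qquad z,w\in\Omega.
$$
In particular, $|f(z)-f(w)|\le\|f\|\,D(z,w)$.
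\end{lem}

\begin{pro}
\label{nec}
An interpolating sequence with constant $M$ satisfies condition {\rm(3)} with
the same $M$. Condition {\rm(3)} implies condition {\rm(4)} with
$\delta=2/M$, $\eta=1/(4M)$, and $A=1+(24MV)^2$.
\end{pro}

\begin{proof}
Given $\{a_n\}$ as in (3), choose $f$ with $\|f\|\le M$ and
$a_nf(z_n)=|a_n|$. By Lemma~\ref{cauchy}(b),
$$
\sum_n|a_n|=\sum_na_n\bigl(f(z_n)-f(z_1)\bigr)
=\int_E\sum_n\frac{a_n}{t-z_n}\,b(t)\,|dt|,
$$
and the first assertion follows.

Assume now that (3) holds. Sums with two terms give the separation. To prove
(\ref{pack}), take finitely many points of $Z$ in $B(w,R)$, and put
$\sigma_n=\min(r_\eta(z_n),R)$. We label these points $z_0,\dots,z_N$ so that
$\sigma_0$ is the largest of the $\sigma_n$. It is enough to show that
$S=\sigma_1+\dots+\sigma_N\le(24MV)^2R$.

Let $k_n(t)=1/(t-z_n)$. Apply (3) with $a_n=\pm\sigma_n$ for $n\ge1$ and
$a_0=-(a_1+\dots+a_N)$, and average over all choices of signs. This gives
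\begin{equation}
\label{sq}
S\le M\int_E\Bigl(\sum_{n=1}^N\sigma_n^2|k_n-k_0|^2\Bigr)^{1/2}|dt|.
\end{equation}
Outside $B(w,2R)$ we have $|k_n-k_0|\le 8R/|t-w|^2$. Since
$\sum_{n\ge1}\sigma_n^2\le RS$, it follows from (\ref{tail}) that this part
of the integral is at most $8V\sqrt{RS}$.

Inside $B(w,2R)$ write $k_n=k_n'+k_n''$, where $k_n'$ equals $k_n$ on
$B(z_n,\sigma_n)$ and vanishes elsewhere. By the choice of $\sigma_n$ and by
(\ref{tail}),
$$
\int_E|k_n'-k_0'|\,|dt|\le2\eta,\qquad
\int_E|k_n''-k_0''|^2\,|dt|\le\frac{8V}{\sigma_n}.
$$
The integrand in (\ref{sq}) does not exceed
$$
\sum_{n=1}^N\sigma_n|k_n'-k_0'|
+\Bigl(\sum_{n=1}^N\sigma_n^2|k_n''-k_0''|^2\Bigr)^{1/2}.
$$
By the Cauchy--Schwarz inequality, its integral over $E\cap B(w,2R)$ is
therefore at most $2\eta S+(2VR)^{1/2}(8VS)^{1/2}$. Altogether,
$$
S\le 2M\eta S+12MV\sqrt{RS}=S/2+12MV\sqrt{RS},
$$
which is the required bound.
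\end{proof}

To treat weak interpolation, we move the points slightly away from $\Gamma$,
so that Theorem~A can be applied.

\begin{pro}
\label{weak}
A weakly interpolating sequence with constant $M$ satisfies condition
{\rm(4)}, with constants depending only on $M$ and $V$.
\end{pro}

\begin{proof}
Let $f_n(z_k)=\delta_{nk}$, $\|f_n\|\le M$. Lemma~\ref{cauchy}(b) gives
$D(z_n,z_k)\ge1/M$ for $n\ne k$. Put
$$
K=K(2M+1),\qquad \eta=\frac1{156VKM},\qquad c=\frac1{48VK}.
$$
The closure of $\Gamma$ in the Riemann sphere is a continuum, so each
component of its complement is conformally equivalent to the half-plane.
(If $\Gamma$ is bounded, infinity is a removable singularity.) Applying
Theorem~A in each component, we see that a weakly interpolating sequence for
$\C\setminus\Gamma$ with constant $2M+1$ is interpolating for
$\C\setminus\Gamma$ with constant $K$.

Take finitely many points $z_n$ in $B(w,R)$, and put
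$\sigma_n=\min(r_\eta(z_n),R)$, $\rho_n=\eta\sigma_n$. Denote by
$\Lambda_\Gamma$ the function $\Lambda$ built with $\Gamma$ in place of $E$.
By Lemma~\ref{cauchy}(a), the mean of $D(z_n,\cdot)$ over $B(z_n,\rho_n)$ is
at most $13V\eta$. By Fubini's theorem, the mean of
$\Lambda_\Gamma(\cdot,c\rho_n)$ over this disc is at most
$$
\frac{|\Gamma\cap B(z_n,2\rho_n)|\cdot2\pi c\rho_n}{\pi\rho_n^2}\le4Vc.
$$
Since $\Gamma$ has zero area, Chebyshev's inequality provides points
$\zeta_n\in B(z_n,\rho_n)\setminus\Gamma$ such that
\begin{equation}
\label{move}
D(z_n,\zeta_n)\le39V\eta=\frac1{4KM},\qquad
\Lambda_\Gamma(\zeta_n,c\rho_n)\le12Vc=\frac1{4K}.
\end{equation}
The first inequality yields $|f_n(\zeta_k)-\delta_{nk}|\le1/(4K)$. In
particular, the points $\zeta_n$ are distinct.

We claim that every subset $Y$ of $\{\zeta_n\}$ is interpolating for
$\C\setminus\Gamma$ with constant $K$. This is clear for one point, and we
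use induction on the number of points. For $\zeta_n\in Y$, the induction
hypothesis gives $g\in H^\infty(\C\setminus\Gamma)$ with $\|g\|\le1/4$ and
$g=f_n$ on $Y\setminus\{\zeta_n\}$. Then $f_n-g$ vanishes on
$Y\setminus\{\zeta_n\}$, its norm is at most $M+1/4$, and its modulus at
$\zeta_n$ is at least $1/2$. Thus $Y$ is weakly interpolating with constant
$2M+1$, and the claim follows.

Now apply Proposition~\ref{nec} to the set $\Gamma$, the points $\zeta_n$,
and the disc $B(w,2R)$. By the second inequality in (\ref{move}), the radius
attached to $\zeta_n$ is at least $c\rho_n=c\eta\sigma_n$. Hence
$$
c\eta\sum_n\sigma_n\le2\bigl(1+(24KV)^2\bigr)R,
$$
which proves (\ref{pack}).
\end{proof}
\bigskip

\subsection{Interpolation by functions of Cauchy integrals.}

The packing condition allows us to assign a piece of $E$ to each point of
$Z$, in such a way that these pieces have bounded overlap. For the Poisson
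kernel of a half-space, assignments of this kind go back to Garnett
\cite{Ga1} and Carleson--Garnett \cite{CG}. In our situation a single piece
may have to be spread over arbitrarily many scales. The proof of the lemma is
given in Section~3.

\begin{lem}
\label{sparse}
Let the points $z_1,\dots,z_N$ satisfy {\rm(\ref{pack})}, and let all the
radii $r_\eta(z_n)$ be finite. Put $p_n=r_{\eta/2}(z_n)$. There are Borel
sets $E_n\subset E\cap B(z_n,2p_n)$ such that
$$
\int_{E_n}\frac{|dt|}{|t-z_n|}\ge\frac\eta4,
$$
and no point belongs to more than $L=L(\eta,A,V)$ of them.
\end{lem}

We combine this lemma with two known devices. The first is the classical
observation that, by (\ref{adm}), a Cauchy integral with bounded real density
maps $\Omega$ into a strip (see \cite[Chapter~I]{Ga2}). The second is the
exponential factor in Jones' interpolation formula \cite{Jo}. Jones' exponent
is a sum of fractions which have positive real part in one half-plane and
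poles in the other, so it is not analytic in $\Omega$. We replace these
fractions by the squares of Cauchy integrals.

\begin{thm}
\label{suf}
Let $\Gamma$ be admissible.

{\rm(a)} A sequence $Z$ satisfies the packing condition if and only if it is
a finite union of interpolating sequences for $\Omega$.

{\rm(b)} If $Z$ is separated and satisfies the packing condition, then there
are $\Phi_n\in H^\infty(\Omega)$ such that
$$
\Phi_n(z_k)=\delta_{nk},\qquad
\sum_n|\Phi_n(z)|\le C(\delta,\eta,A,V),\quad z\in\Omega.
$$
\end{thm}

Since $\sum w_n\Phi_n$ takes the values $w_n$ at the points $z_n$, part (b)
completes the proof of Theorem~\ref{main}.

\begin{proof}
A finite union of interpolating sequences satisfies (\ref{pack}) for small
$\eta$, by Proposition~\ref{nec}. Conversely, assume (\ref{pack}). We first
treat finite $Z$, with constants depending only on $\eta$, $A$, $V$, and, in
part (b), on $\delta$.

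Step A. We construct functions $h_n$ analytic in $\Omega$ such that
\begin{equation}
\label{hn}
h_n(z_n)=1,\qquad\sum_n|h_n(z)|\le C_1,\quad z\in\Omega.
\end{equation}
Applying (\ref{pack}) to a large disc, we see that $r_\eta(z_n)=\infty$ for
at most $A$ points. For these we take $h_n=1$. Label the other points
$z_1,\dots,z_N$ so that $p_1\ge\dots\ge p_N$, and take the sets $E_n$ from
Lemma~\ref{sparse}.

Either the real or the imaginary part of $\tau(t)/(t-z_n)$ has norm at least
$\eta/8$ in $L^1(E_n)$. Let $g_n$ be the sign of that part, and put
$$
F_n(z)=\int_{E_n}\frac{g_n(t)\tau(t)}{t-z}\,|dt|.
$$
These functions are analytic in $\Omega$. The densities $g_n$ are real, and
the sets $E_n$ overlap at most $L$ times. Using (\ref{adm}), we get
\begin{equation}
\label{strip}
|F_n(z_n)|\ge\frac\eta8,\qquad\sum_n|\im F_n(z)|\le LV,\quad z\in\Omega.
\end{equation}

Let $S_n=\sum_{k\ge n}|F_k|^2$, $S_{N+1}=0$. To estimate $S_n(z_n)$, divide
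the indices $k\ge n$ into two groups. If $|z_k-z_n|<4p_n$, then
$E_k\subset B(z_n,6p_n)$. Summing over these $k$ and using (\ref{tail}), we
obtain
$$
\sum|F_k(z_n)|\le L\Lambda(z_n,6p_n)\le L(\eta/2+6V).
$$
For the remaining $k\ge n$, the set $E_k$ lies outside $B(z_n,2p_n)$, and
$|E_k|\le2Vp_n$. For this group, the Cauchy--Schwarz inequality and
(\ref{tail}) give
$$
\sum|F_k(z_n)|^2\le2Vp_n\,L\int_{E\setminus B(z_n,2p_n)}
\frac{|dt|}{|t-z_n|^2}\le2LV^2.
$$
Thus $S_n(z_n)\le C_2=L^2(\eta/2+6V)^2+2LV^2$.

Now define
$$
G_n=F_n^2\exp\Bigl(-\sum_{k\ge n}F_k^2\Bigr).
$$
Since $\re F_k^2=|F_k|^2-2(\im F_k)^2$, we deduce from (\ref{strip}) that
$$
|G_n|\le e^{2L^2V^2}(S_n-S_{n+1})e^{-S_n}
\le e^{2L^2V^2}\bigl(e^{-S_{n+1}}-e^{-S_n}\bigr).
$$
Hence $\sum|G_n|\le e^{2L^2V^2}$ everywhere in $\Omega$. On the other hand,
$|G_n(z_n)|\ge(\eta/8)^2e^{-C_2}$. The functions $h_n=G_n/G_n(z_n)$ therefore
satisfy (\ref{hn}).

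Step B. Join two distinct indices $n$, $k$ by an edge if $|h_n(z_k)|$ or
$|h_k(z_n)|$ exceeds $1/(2C_1)$. By (\ref{hn}), for every $k$ there are fewer
than $2C_1^2$ indices $n$ with $|h_n(z_k)|>1/(2C_1)$. Hence a subgraph with
$j$ vertices has at most $2C_1^2j$ edges, and so contains a vertex of degree
at most $4C_1^2$. By induction on the number of vertices, we can divide the
indices into $\nu\le4C_1^2+1$ classes with no edges inside a class.

For each class $J$ we have
$$
\sum_{n\in J,\,n\ne k}|h_n(z_k)|^2\le\frac12,\qquad k\in J.
$$
Thus the matrix $\bigl(h_n(z_k)^2\bigr)_{k,n\in J}$ has an inverse $(c_{nk})$
with $\sum_k|c_{nk}|\le2$ for every $n$. The functions
$\varphi_k=\sum_{n\in J}c_{nk}h_n^2$ satisfy
\begin{equation}
\label{class}
\varphi_k(z_j)=\delta_{jk}\quad(j,k\in J),\qquad
\sum_{k\in J}|\varphi_k|\le2C_1^2.
\end{equation}

Step C. Suppose that $Z$ is also separated, and fix $n\ne k$. Choosing signs
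as in Step~A, we find a real function $g$ on $E$, with bounded support and
$|g|\le1$, such that $F(z)=\int_Eg\tau\,|dt|/(t-z)$ satisfies
$|F(z_k)-F(z_n)|\ge\delta/3$. After multiplying $g$ by a number from $(0,1]$,
we may assume that equality holds here. Put $H=(F-F(z_n))/(2V+\delta)$. Then
$|\im H|\le1$ in $\Omega$, and $|H(z_k)|=\delta/(6V+3\delta)<1/3$. Therefore
$\psi_{nk}=\sin H/\sin H(z_k)$ satisfies
$$
\psi_{nk}(z_n)=0,\qquad\psi_{nk}(z_k)=1,\qquad
\|\psi_{nk}\|\le C_3=12(2V+\delta)/\delta.
$$
It remains to merge the classes, as in Varopoulos' union theorem \cite{Va}.
For $n$ in the class $J$, put
$$
\Phi_n=\varphi_n\prod_{J'\ne J}
\Bigl(1-\sum_{k\in J'}\psi_{nk}\varphi_k\Bigr).
$$
The factor corresponding to $J'$ equals $1$ at $z_n$, and vanishes at $z_k$
for $k\in J'$. Hence $\Phi_n(z_k)=\delta_{nk}$ for all $n$ and $k$. By
(\ref{class}),
$$
\sum_n|\Phi_n|\le2\nu C_1^2(1+2C_1^2C_3)^{\nu}.
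$$

Finally, if $Z$ is infinite, we apply these constructions to its initial
segments. By Montel's theorem and the diagonal process, along a subsequence
the class of each index stabilizes, and each $\varphi_n$ (and, in part (b),
each $\Phi_n$) converges locally uniformly. The identities and the bounds
pass to the limit. In particular, by (\ref{class}), each of the limit classes
is an interpolating sequence.
\end{proof}

\begin{rmk}
Theorem~B is a special case of Theorem~\ref{suf}(a). Indeed, let
$y=\im z>0$ and $\frac1\pi\int_Ey|t-z|^{-2}dt\ge c$. By (\ref{tail}) with
$V=\pi$, the part of $E$ outside $B(z,4y/c)$ contributes at most $c/2$. Since
$y\le|t-z|$, we get $\Lambda(z,4y/c)\ge\pi c/2$. Thus $r_c(z)\le4y/c$, and
(\ref{carl}) implies (\ref{pack}).
\end{rmk}

\begin{rmk}
\label{hom}
If $E$ is homogeneous, then $\Lambda(z,2\dist(z,E))\ge c/2$. In this
classical case $r_\eta(z_n)$ may therefore be replaced in (\ref{pack}) by
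$\dist(z_n,E)$.
\end{rmk}
\bigskip

We now give two examples. The first shows that the replacement made in
Remark~\ref{hom} is impossible in general, even for real sequences. The
second shows that Theorem~\ref{main} fails without hypothesis (\ref{adm}).

\begin{pro}
{\rm(a)} There are a closed set $E\subset\R$ and a separated sequence
$Z\subset\R\setminus E$ such that
$$
\sum_{z_n\in B(w,R)}\min(\dist(z_n,E),R)\le2R,\qquad w\in\C,\ R>0,
$$
but $Z$ is not a finite union of interpolating sequences.

{\rm(b)} There are a closed subset $E$ of a regular set, and a sequence $Z$
which satisfies condition {\rm(4)} but is not interpolating.
\end{pro}

\begin{proof}
(a) Let $q\ge5$ be odd, and let $\e=1/\log q$. Take $[q,q+1]$ as the interval
of generation $0$. Divide each interval $I$ of generation $j<q$ into $q$
equal parts, and mark its center $x_I$. Discard the middle part, and assign
the other $q-1$ parts to generation $j+1$. From each interval of generation
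$q$ keep the concentric closed interval of relative length $\e$. Let $E$ be
the union of the intervals kept, and let $Z$ be the set of marked points,
taken over all $q$.

Since $(1-1/q)^q\ge1/4$, the density of $E$ in an interval of any generation
lies between $\e/4$ and $\e$. Hence, for $1\le m\le(q-1)/2$,
\begin{equation}
\label{exa}
\frac\e2\sum_{k=1}^m\frac1{k+\frac12}\le
\Lambda\Bigl(x_I,\bigl(m+\tfrac12\bigr)\frac{|I|}q\Bigr)\le
2\e\sum_{k=1}^m\frac1{k-\frac12}.
\end{equation}
In particular, $\Lambda(x_I,|I|/2)\ge\frac\e2\log\frac{q+2}3\ge\frac14$.

Any two marked points can be written as $x_I$ and $x_J$ with $x_J\notin I$.
Since $D(z,w)\ge\frac12\Lambda(z,|z-w|)$, we get $D(x_I,x_J)\ge1/8$.
Moreover, there are points of $E$ between $x_I$ and $x_J$. The open intervals
with centers $z_n$ and radii $\dist(z_n,E)$ are therefore disjoint, and this
gives the inequality in the statement.

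Now fix $\eta$ and $m$. If $q$ is large, then (\ref{exa}) gives
$r_\eta(x_I)\ge m|I|/q$ for all marked points in $[q,q+1]$. The sum in
(\ref{pack}) for the disc $B(q+\frac12,1)$ is then at least
$$
\frac mq\sum_{j<q}\Bigl(1-\frac1q\Bigr)^j\ge\frac m4.
$$
Thus (\ref{pack}) fails for every $\eta$, and Theorem~\ref{suf}(a) applies.

\smallskip\noindent
(b) Let $\Gamma_0$ be the union of the unit circle and $[-1,1]$, and let
$I=[-\frac12,\frac12]$. For an odd $q\ge3$ and $0<\lambda<1/(100q)$, put
$\xi=e^{2\pi i/q}$ and $T_j(z)=\xi^j+\lambda z$, $1\le j<q$. Let
$\mathcal T_m$ consist of the identity and all compositions of at most $m$ of
these maps, and let $X_m$ be the union of the segments $T(I)$,
$T\in\mathcal T_m$. Define
$$
Q_0(t)=\frac1{t-1},\qquad
Q_{m+1}(t)=\frac1q\Bigl(\frac1{t-1}+\frac1\lambda\sum_{j=1}^{q-1}
Q_m(T_j^{-1}t)\Bigr).
$$
Then $Q_m$ is a sum of simple fractions with poles at the points $T(1)$,
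$T\in\mathcal T_m$. Its residues are positive and add up to $1$.

Let $\lambda\to0$. On $I$, the function $Q_{m+1}$ tends uniformly to
$t^{q-1}/(t^q-1)$. On the set $T_j(X_m)$, whose length is $O(\lambda)$, all
the terms of $Q_{m+1}$ except the $j$-th stay bounded. Hence the numbers
$\alpha_m=\limsup_{\lambda\to0}\int_{X_m}|Q_m|\,|dt|$ satisfy
$$
\alpha_0=\log3,\qquad
\alpha_{m+1}\le\frac{2^{2-q}}q+\Bigl(1-\frac1q\Bigr)\alpha_m.
$$
Take $m=q^2$. Then $\alpha_m\le2^{2-q}+e^{-q}\log3$, and for small $\lambda$,
\begin{equation}
\label{exb}
\int_{X_m}|Q_m|\,|dt|<2^{3-q}.
\end{equation}

For $T\in\mathcal T_m$, call $T(\Gamma_0)$ a copy with center $T(0)$ and size
$|T'|$, and call it the parent of the copies $TT_j(\Gamma_0)$. If $\lambda$
is small, then any two copies which are not parent and child are at a
distance of at least $100$ times the smaller size. Indeed, by rescaling we
may assume that their last common ancestor is $\Gamma_0$. If neither of them
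is $\Gamma_0$, then they shrink to different roots of unity. Otherwise one of
them is $\Gamma_0$, and the other lies within $2\lambda^2$ of a point
$\xi^j+\lambda\xi^k$. Since $q$ is odd, $\xi^j\notin\R$ and
$\re\xi^{k-j}\ne0$, so the distance from that point to $\Gamma_0$ is of order
$\lambda$. We fix $\lambda=\lambda(q)$ with this property and with
(\ref{exb}).

Translate the $q$-th configuration by $10^q$. Let $\Gamma$ be the union of
$\R$ and all the copies, $E$ the union of the segments $T(I)$, and $Z$ the
set of points $T(1)$, taken over all $q$. Then $\Gamma$ is closed and
connected.

To check (\ref{reg}), fix $B(w,R)$, and call a copy large if its size exceeds
$R$. At most two large copies meet $B(w,4R)$. Hence the part $Y$ of
$B(w,4R)$ covered by $\R$ and the large copies has length at most $CR$, with
an absolute constant $C$. Consider a copy which is not large, and whose
parent is large or absent; let $c$ be its center and $\ell$ its size.
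Together with its descendants, it lies in $B(c,2\ell)$ and has length at most
$10\ell$. If this family meets $B(w,R)$, then $|Y\cap B(c,\ell)|\ge\ell$. The
discs $B(c,\ell)$ are disjoint, and so $|\Gamma\cap B(w,R)|\le11|Y|$.

Next we check condition (4). Let $z=T(1)$ have size $\ell$, and let
$z'\in Z$ be another point, of size at least $\ell$. Then $|z-z'|\ge\ell$.
Integration over $T(I)$ gives $D(z,z')\ge\frac25\log3$. It also gives
$r_1(z)\le\frac32\ell$. A disc $B(w,R)$ contains at most one point of $Z$ of
size at least $2R$. The segments $T(I)$ of its other points are disjoint and
lie in $B(w,4R)$. Thus (\ref{pack}) holds with $\eta=1$ and $A=1+6V$.

Finally, let $P_q$ be the translate of $Q_{q^2}$. By (\ref{exb}),
$$
\int_E|P_q|\,|dt|\le2^{3-q}+\sum_{q'\ne q}\frac4{|10^q-10^{q'}|}\to0,
\qquad q\to\infty.
$$
The functions $P_q-P_{q+2}$ show that condition (3) fails. By
Proposition~\ref{nec}, the sequence $Z$ is not interpolating.
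\end{proof}

\medskip
Let us record two consequences of Theorem~\ref{main}. Put
$$
\rho_\Omega(z,w)=\sup\{|f(z)|:f\in H^\infty(\Omega),\ \|f\|\le1,\ f(w)=0\}.
$$
In the disc, Theorem~A says that interpolation is equivalent to
\begin{equation}
\label{prod}
\inf_n\prod_{k\ne n}\rho_\Omega(z_n,z_k)>0.
\end{equation}
Berndtsson, Chang and Lin \cite{BCL} proved that (\ref{prod}) is sufficient
in the polydisc, and raised the question of its sufficiency in general.
Recently Maletzki \cite{Mal} obtained interpolation in every dual uniform
algebra under the stronger assumption that the products $\delta_n$ in
(\ref{prod}) satisfy $\sum(1-\delta_n)^{1/3}<\infty$. For our domains,
(\ref{prod}) itself is enough.

\begin{cor}
Let $E$ be a closed subset of an admissible set, for instance of $\R$. Then
every sequence satisfying {\rm(\ref{prod})} is interpolating for
$\Omega=\C\setminus E$.
\end{cor}

\begin{proof}
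Multiplying the extremal functions for $\rho_\Omega(z_n,z_k)$, $k\ne n$, and
using Montel's theorem, we see that the sequence is weakly interpolating.
\end{proof}

Gonz\'alez and Nicolau \cite{GN} determined which quasiconformal self-maps of
the half-plane preserve interpolating sequences. Condition (4) gives an
invariance statement valid for all Denjoy domains.

\begin{cor}
Let $\Psi$ be a bi-Lipschitz homeomorphism of the plane, and let both $E$ and
$\Psi(E)$ be closed subsets of admissible sets. Then $Z$ is interpolating for
$\C\setminus E$ if and only if $\Psi(Z)$ is interpolating for
$\C\setminus\Psi(E)$.
\end{cor}

\begin{proof}
Let $\kappa$ be the bi-Lipschitz constant, and mark by a tilde the quantities
attached to $\Psi(E)$. Then
$\widetilde D(\Psi z,\Psi w)\ge\kappa^{-4}D(z,w)$ and
$\widetilde\Lambda(\Psi z,\kappa r)\ge\kappa^{-2}\Lambda(z,r)$. The latter
inequality gives $\widetilde r_{\eta/\kappa^2}(\Psi z)\le\kappa r_\eta(z)$.
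Thus $\Psi$ preserves condition (4), and so does $\Psi^{-1}$.
\end{proof}
\bigskip

\subsection{Estimates of Cauchy potentials.}

It remains to establish Lemmas~\ref{cauchy} and \ref{sparse}. Neither proof
uses (\ref{adm}).

\begin{proof}[Proof of Lemma~{\rm\ref{cauchy}}]
(a) The mean of $1/|t-\zeta|$ over $\zeta\in B(z,\rho)$ is always at most
$2/\rho$, and it is at most $2/|t-z|$ if $|t-z|\ge2\rho$. So it never exceeds
$4/|t-z|$. Consequently, the mean of
$$
\Bigl|\frac1{t-z}-\frac1{t-\zeta}\Bigr|=\frac{|z-\zeta|}{|t-z|\,|t-\zeta|}
$$
is bounded both by $5/|t-z|$ and by $4\rho/|t-z|^2$. We integrate the first
bound over $E\cap B(z,\sigma)$ and the second over the rest of $E$, and use
(\ref{tail}).

(b) Since $E$ has zero area, $f$ defines a distribution in the plane. Let $U$
be a bounded open set, and let $\varphi\in C_0^\infty(U)$, $|\varphi|\le1$.
Given $\e>0$, cover the compact set $X=E\cap\supp\varphi$ by finitely many
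open discs whose radii are less than $\e$ and add up to at most
$|E\cap U|+\e$. Let $W$ be their union. The function $f\varphi$, extended by
zero, is smooth off $X$. With $m_2$ denoting area, Green's formula gives
$$
\Bigl|\int_{\C\setminus W}f\,\bar\partial\varphi\,dm_2\Bigr|
=\frac12\Bigl|\int_{\partial W}f\varphi\,dz\Bigr|
\le\pi\|f\|\,(|E\cap U|+\e).
$$
The area of $W$ tends to zero with $\e$. Hence $\bar\partial f$ is a measure
whose variation on every such $U$ is at most $\pi\|f\|\,|E\cap U|$. By the
Radon--Nikodym theorem, $\bar\partial f=-\pi b\,|dt|$ for a function $b$ on
$E$ with $|b|\le\|f\|$.

Fix $w\in\Omega$, and denote by $g(z)$ the integral in the statement. Then
$g$ is analytic in $\Omega$, and $|g(z)|\le\|f\|\,D(w,z)$. By part (a), $g$
is locally integrable in the plane, and Fubini's theorem gives
$\bar\partial g=-\pi b\,|dt|$. By Weyl's lemma, $f-f(w)-g$ extends to an
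entire function. By part (a) with $\sigma=\rho$ and by (\ref{tail}), the mean
of its modulus over $B(w,\rho)$ is $O(\log\rho)$ as $\rho\to\infty$. Hence
this function is constant. It vanishes at $w$, so it is zero.
\end{proof}

\begin{proof}[Proof of Lemma~{\rm\ref{sparse}}]
Write $r_n=r_\eta(z_n)$, $B_n=B(z_n,2p_n)$, and
$\ell_n(s)=|E\cap B(z_n,s)|$. We have $0<p_n\le r_n<\infty$, and
\begin{equation}
\label{levels}
\Lambda(z_n,p_n)\le\frac\eta2<\Lambda(z_n,2p_n),\qquad
\Lambda(z_n,2r_n)>\eta.
\end{equation}

Step A. We choose a scale on which the density of $E$ controls $p_n$. By
(\ref{levels}),
$$
\frac\eta2<\Lambda(z_n,2r_n)-\Lambda(z_n,p_n)\le
\sum_{j\ge1,\ 2^jp_n<4r_n}\frac{\ell_n(2^jp_n)}{2^{j-1}p_n}.
$$
Since $\sum_{j\ge1}2^{-j/2}<5/2$, at least one $j$ in this sum satisfies
$\ell_n(2^jp_n)\ge\frac\eta{10}2^{j/2}p_n$. For this $j$, put $s_n=2^jp_n$
and $\theta_n=\ell_n(s_n)/s_n$. Then
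\begin{equation}
\label{scale}
s_n<4r_n,\qquad\theta_n\le V,\qquad p_n\le100\,\eta^{-2}\theta_n^2s_n.
\end{equation}

Step B. We turn (\ref{pack}) into a packing condition relative to $E$.
Namely, for every disc $B(w,R)$,
\begin{equation}
\label{rel}
\sum_{z_n\in B(w,R)}|E\cap B_n\cap B(w,R)|\le A_1|E\cap B(w,5R)|,
\end{equation}
where $A_1=A+3200AV^2\eta^{-2}$.

Put $X=E\cap B(w,5R)$. By (\ref{pack}), at most $A$ terms in (\ref{rel}) have
$r_n>R$, and each of them is at most $|X|$. Let $J$ be the set of the other
indices. For $n\in J$ we have $B(z_n,s_n)\subset B(w,5R)$.

Given $\lambda>0$, go through the discs $B(z_n,s_n)$ with $n\in J$ and
$\theta_n>\lambda$ in order of decreasing radii. Select each disc which is
disjoint from those selected earlier. The selected discs $B(z_j,s_j)$ satisfy
$\sum s_j\le|X|/\lambda$. Every disc $B(z_n,s_n)$ of the family meets a
selected disc with $s_j\ge s_n$. In this case $z_n\in B(z_j,2s_j)$ and
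$s_n\le4\min(r_n,2s_j)$. Applying (\ref{pack}) to the discs $B(z_j,2s_j)$, we
get
$$
\sum_{n\in J,\ \theta_n>\lambda}s_n\le8A\sum_js_j\le\frac{8A|X|}\lambda.
$$
Multiply by $2\lambda$ and integrate over $0<\lambda<V$ to obtain
$\sum_{n\in J}\theta_n^2s_n\le16AV|X|$. Together with (\ref{scale}) and the
bound $|E\cap B_n|\le2Vp_n$, this proves (\ref{rel}).

Step C. We let each point $t\in E$ serve the nearest $z_n$ among those for
which $t\in B_n$. Let $N_n(t)$ be the number of indices $k$ such that
$$
t\in B_k,\qquad|t-z_k|\le|t-z_n|.
$$
If $t\in B(z_n,s)$, then all these $z_k$ lie in $B(z_n,2s)$. Hence
(\ref{rel}) gives
$$
\int_{E\cap B(z_n,s)}N_n(t)\,|dt|\le A_1\ell_n(10s),\qquad s>0.
$$
Writing $1/|t-z_n|=\int_{|t-z_n|}^\infty s^{-2}ds$, and using (\ref{tail})
and (\ref{levels}), we obtain
\begin{align*}
\int_{E\cap B_n}\frac{N_n(t)}{|t-z_n|}\,|dt|
&\le A_1\int_0^\infty\ell_n\bigl(\min(10s,20p_n)\bigr)\,\frac{ds}{s^2}\\
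&=10A_1\Lambda(z_n,20p_n)\le10A_1(\eta/2+20V).
\end{align*}
Put
$$
L=40A_1(\eta/2+20V)/\eta,\qquad E_n=\{t\in E\cap B_n:N_n(t)\le L\}.
$$
By Chebyshev's inequality, the integral of $1/|t-z_n|$ over
$(E\cap B_n)\setminus E_n$ is at most $\eta/4$. By (\ref{levels}), the
integral over $E_n$ is therefore at least $\eta/4$.

Finally, fix $t$, and among the indices $n$ with $t\in E_n$ take one for
which $|t-z_n|$ is largest. All these indices are counted in $N_n(t)$, so
there are at most $L$ of them.
\end{proof}

\end{document}
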